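\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Xo}{X^{\circ}}
\newcommand{\Fb}{\overline{F}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\pr}{pr}
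\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\id}{id}

\title{The classification of irregular Sasakian cones over homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every dimension, the weighted homogeneous isolated
singularities that have an effective action of a torus of dimension at least
two and whose link is an integral homology sphere. Apart from affine space,
they are the hypersurfaces
\[
u_1v_1+\dots+u_kv_k+f(z_0,\dots,z_e)=0,\qquad k,e\geqslant 1,
\]
where the link of $f$ is again an integral homology sphere. This determines
the cones of all irregular Sasakian structures on homology spheres.

It follows that a homology sphere of dimension at least five has an irregular
Sasakian structure if and only if it is a homotopy sphere bounding a
parallelizable manifold. We also obtain the sharp bound
$\lfloor n/4\rfloor+1$ for the dimension of the Sasaki cone of an exotic
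$n$-sphere.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{intro}

In \cite{Mum61} Mumford proved that a normal surface singularity whose link is
a sphere is a smooth point. Brieskorn \cite{Bri66} showed that this fails in
higher dimensions: for $m\geqslant 3$, every homotopy $(2m-1)$-sphere that
bounds a parallelizable manifold is the link of a weighted homogeneous
hypersurface singularity. These links carry Sasakian structures, and they are
the source of the Sasaki--Einstein metrics on spheres found in
\cite{BGK05,CS19,LST22}. Much less is known about which other singularities
have spheres as links. For instance, Seade \cite[Question 1.8]{Sea19} asks
whether a homotopy sphere that bounds no parallelizable manifold can be a link.
For weighted homogeneous singularities this amounts to asking whether such a
sphere can be Sasakian.

In this paper we solve the classification problem for irregular Sasakian
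structures, and more generally for all Sasakian structures that have an
infinitesimal automorphism independent of the Reeb field. The cone of such a
structure is acted on by an algebraic torus $T$ of dimension at least two. The
classification was previously known when $\dim T\geqslant m-1$, where $m$ is
the complex dimension of the cone. In that range it follows from the list of
isolated factorial singularities of complexity one due to Liendo and S\"u\ss{}
\cite[Theorem 6.5]{LS13}; see \cite[Corollary 2.5]{Sus18}. This covers all
irregular structures on $S^5$, but not on any sphere of higher dimension.

Our main result has no restriction on the complexity, the embedding dimension
or the type of the singularity. The word \emph{cone} is defined in
Section~\ref{cones}.

\begin{thm}[Classification]
\label{thm:main}
Let $(X,T)$ be a cone of dimension $m$ with $\dim T\geqslant 2$, and assume
that its link is an integral homology sphere. Then $X$ is $T$-equivariantly
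isomorphic to one of the following:
\begin{enumerate}
\item the affine space $\C^m$ with a linear action;
\item a hypersurface
\begin{equation}
\label{eq:normal}
u_1v_1+\dots+u_kv_k+f(z_0,\dots,z_e)=0,\qquad k,e\geqslant1,\quad 2k+e=m,
\end{equation}
where $f$ is a weighted homogeneous polynomial with an isolated critical point
whose link is an integral homology $(2e-1)$-sphere. The torus acts diagonally,
and the weights of $z_0,\dots,z_e$ are proportional.
\end{enumerate}
Conversely, every hypersurface \eqref{eq:normal} with such an $f$ is a cone for
a torus of dimension $k+1$, and its link is a homotopy sphere.
\end{thm}

If $X$ is known to be a hypersurface, then the presence of quadratic terms
follows from Saito's theorem on the uniqueness of weights \cite{Sai71}. The
content of Theorem~\ref{thm:main} is that the topology of the link forces $X$
to be a hypersurface. This determines the underlying manifolds.

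\begin{thm}
\label{thm:sasaki}
Let $M$ be a closed smooth integral homology sphere of odd dimension
$n\geqslant5$. The following are equivalent.
\begin{enumerate}
\item $M$ admits an irregular Sasakian structure.
\item $M$ admits a Sasakian structure whose automorphism group has dimension at
least two.
\item $M$ is a homotopy sphere that bounds a parallelizable manifold.
\end{enumerate}
\end{thm}

The rank of the automorphism group of a Sasakian structure is the dimension of
its Sasaki cone. On the standard $n$-sphere it can be as large as $(n+1)/2$.

\begin{cor}
\label{cor:rank}
If the automorphism group of a Sasakian integral homology $n$-sphere,
$n\geqslant5$, has rank greater than $\lfloor n/4\rfloor+1$, then its cone is
affine space and the manifold is the standard sphere. The rank
$\lfloor n/4\rfloor+1$ is attained on every exotic $n$-sphere that bounds a
parallelizable manifold, including the exotic Kervaire spheres.
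\end{cor}

\begin{ex}
For $n=7$ the only possibility in \eqref{eq:normal} is $k=1$, $e=2$. A normal
weighted homogeneous surface singularity whose link is an integral homology
sphere is a Brieskorn complete intersection \cite{Neu83}. Hence the cones of
irregular Sasakian homology $7$-spheres are $\C^4$ and
\[
uv+x^{a}+y^{b}+z^{c}=0,\qquad a,b,c\geqslant2\ \text{pairwise coprime}.
\]
\end{ex}

\begin{remark}
Both hypotheses of Theorem~\ref{thm:main} are needed. The cone over the quintic
del Pezzo threefold has an action of a two-dimensional torus and its link is a
rational homology $7$-sphere, but its embedding dimension is seven. For
$\dim T=1$, the Seifert homology $3$-spheres give cones of arbitrarily large
embedding dimension. Thus we answer Seade's question negatively for cones with
$\dim T\geqslant2$, and we make no claim about it for other singularities.
\end{remark}

The proof cuts $X$ down by one group of equations at a time, in the manner of
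Kobayashi--Ochiai \cite{KO73} and Fujita \cite{Fuj90}. The subvarieties we cut
out come from a Bia{\l}ynicki-Birula decomposition. Because the link is an
integral homology sphere, consecutive strata are attached with degree one. If a
stratum is singular along the next one, we construct a nonzero class of negative
degree in a group $H^q(\Omega^p)$ of the punctured cone. The Akizuki--Nakano
theorem forbids this class until the middle dimension is reached. Working from
both ends leaves only a middle piece, which is the hypersurface $f=0$. Our use
of weights in local cohomology along the strata follows ideas of Kempf
\cite{Kem78} and Teleman \cite{Tel00}.

Section~\ref{sect2} collects the background on cones and the vanishing theorem.
In Section~\ref{sect3} we introduce the stratification and determine how the
strata are attached. In Section~\ref{sect4} we construct equations for the
strata up to the middle dimension. Section~\ref{sect5} contains the proofs of
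the results stated above. A local computation is postponed to
Appendix~\ref{appx}.

\section{Sasakian structures and cones}
\label{sect2}

\subsection{Cones}
\label{cones}

\begin{definition}
A \emph{cone} $(X,T)$ is a normal complex affine variety $X=\Spec R$ of
dimension $m\geqslant2$ with an effective action of an algebraic torus $T$,
subject to two conditions.
\begin{enumerate}
\item Some one-parameter subgroup $\rho\colon\C^*\hookrightarrow T$ defines a
grading $R=\bigoplus_{j\geqslant0}R_j$ with $R_0=\C$.
\item The complement $\Xo=X\setminus\{o\}$ of the vertex is smooth.
\end{enumerate}
The \emph{link} of $X$ is the closed manifold $\Xo/\rho(\R_{>0})$.
\end{definition}

We fix $\rho$. The torus acts on functions, forms and cohomology classes by
pull-back, so that $g$ and $dg$ have the same weight. An eigenvector of $T$ is
called \emph{homogeneous}. The weight with respect to $\rho$ is called the
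\emph{degree}, and a subscript $j$ denotes the part of degree $j$.

We use the following standard dictionary; see \cite{BG08}, \cite{vC11} and
\cite[Section 2]{CS18}. Let $M$ be a closed Sasakian manifold of dimension
$2m-1\geqslant3$, and let $K$ be a compact torus of automorphisms containing
the Reeb flow. Then the K\"ahler cone of $M$, completed by its vertex, is a
cone for the complexification of $K$, and its link is diffeomorphic to $M$.
Conversely, let $(X,T)$ be a cone and let $K\subset T$ be the maximal compact
subgroup. Every element of the Lie algebra of $K$ close to the generator of
$\rho$ is the Reeb field of a $K$-invariant Sasakian structure on the link. A
Sasakian structure is \emph{irregular} if the closure of its Reeb flow has
dimension at least two.

\subsection{The vanishing theorem}

\begin{theorem}[{\cite{AN54,Bai56,Bai57}}]
\label{thm:AN}
Let $Z$ be a compact complex orbifold and let $L$ be a positive orbifold line
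bundle on $Z$. Then
\begin{align*}
H^q(Z,\Omega^p_Z\otimes L^{-1})&=0\quad\text{for } p+q<\dim Z,\\
H^q(Z,K_Z\otimes L)&=0\quad\text{for } q>0.
\end{align*}
\end{theorem}

This is the Kodaira--Akizuki--Nakano theorem. Its proof uses the pointwise
Bochner--Kodaira--Nakano identity and Hodge theory, and the latter holds on
orbifolds by \cite{Bai56}. We need it in the following form. Cohomology of
sheaves of modules on varieties is always algebraic.

\begin{lemma}
\label{lem:vanish}
For a cone of dimension $m$ we have
\begin{align}
\label{eq:van1}
H^q(\Xo,\Omega^p)_j&=0\quad\text{for } j<0,\ p+q<m-1,\\
\label{eq:van2}
H^q(\Xo,\Omega^m)_j&=0\quad\text{for } j>0,\ q>0.
\end{align}
\end{lemma}

\begin{proof}
The quotient $Z=\Xo/\rho(\C^*)$ is a projective orbifold of dimension $m-1$.
Functions of degree $j$ are the sections of $L^j$ for a positive orbifold line
bundle $L$. The quotient map $\varpi$ to the underlying variety is affine, and
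contraction with the vector field generating $\rho$ gives exact sequences
\[
0\to\Omega_Z^p\otimes L^j\to(\varpi_*\Omega^p_{\Xo})_j
\to\Omega_Z^{p-1}\otimes L^j\to0 .
\]
Both statements now follow from GAGA and Theorem~\ref{thm:AN}.
\end{proof}

\section{The stratification of the cone}
\label{sect3}

From now until the end of the proof of Theorem~\ref{thm:main} we assume that
$\dim T\geqslant2$ and that the link is an integral homology sphere. Singular
cohomology has integer coefficients unless stated otherwise.

\subsection{Slopes}
\label{slopes}

Choose a minimal set of homogeneous generators of $R$. Given a second
one-parameter subgroup $\lambda$ of $T$, define the \emph{slope} of a
nonconstant homogeneous function $g$ to be $\wt_\lambda(g)/\deg g$. We choose
$\lambda$ so that two generators have the same slope only if their $T$-weights
are proportional. The action is effective and $\dim T\geqslant 2$, so at least
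two slopes occur.

For $x\in\Xo$, the \emph{lower} and \emph{upper slopes} of $x$ are the least
and the greatest slope of a generator not vanishing at $x$. For $a\in\Q$,
choose a one-parameter subgroup that is a positive multiple of
$\lambda-a\rho$. Its fixed points in $\Xo$ are the points whose two slopes both
equal $a$. If $x$ has lower slope $a$, then the limit of $x$ under this
subgroup as $t\to0$ exists and is such a fixed point: it is obtained by setting
the generators of slope greater than $a$ equal to zero. The same holds for the
upper slope and $t\to\infty$. Hence the same numbers
\[
a_0<a_1<\dots<a_r,\qquad r\geqslant1,
\]
occur as lower and as upper slopes. Let $\lambda_i$ be the subgroup attached to
$a_i$, and let $F_i\subset\Xo$ be its fixed locus. Define
\begin{align*}
X^i&=\{o\}\cup\{x:\text{the lower slope of $x$ is at least }a_i\},\\
X_i&=\{o\}\cup\{x:\text{the upper slope of $x$ is at most }a_i\},
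\end{align*}
and put $X^{r+1}=\{o\}$. These are closed $T$-invariant subsets, which we give
the reduced structure. We also write
\[
S_i=X^i\setminus X^{i+1},\qquad W_i=X\setminus X^{i+1},\qquad
\Fb_i=X^i\cap X_i=F_i\cup\{o\}.
\]
Thus $S_i$ is closed in the open set $W_i=S_0\cup\dots\cup S_i$, and
$W_{-1}=\emptyset$, $W_r=\Xo$. The limit under $\lambda_i$ defines a
$T$-equivariant retraction
\[
\pi_i\colon X^i\to\Fb_i,\qquad \pi_i^{-1}(o)=X^{i+1}.
\]

The fixed set of a smooth circle action on a closed integral homology sphere is
empty or an integral homology sphere \cite[Chapter III, Section 10]{Bre72}.
Each component of $F_i/\rho(\R_{>0})$ has odd dimension. So $F_i$ is connected
and has the integral cohomology of $S^{2e_i-1}$, where
$e_i=\dim F_i\geqslant1$.

Let $k_i$ and $l_i$ be the numbers of negative and positive weights of
$\lambda_i$ on the cotangent space of $X$ at a point of $F_i$. Then
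\[
k_i+e_i+l_i=m .
\]
By the theorem of Bia{\l}ynicki-Birula \cite{BB73}, $S_i$ is smooth of
codimension $k_i$, and $\pi_i\colon S_i\to F_i$ is a Zariski locally trivial
bundle of affine spaces. Along $F_i$, the conormal bundle of $S_i$ is the part
of the cotangent bundle of $X$ with negative weights.

\subsection{Attaching maps}

\begin{lemma}
\label{lem:index}
We have $k_0=0$ and $k_{i+1}=k_i+e_i$ for $0\leqslant i\leqslant r$, where
$k_{r+1}=m$. In particular $k_i-l_i$ is strictly increasing, $l_0>0$ and
$l_r=0$.
\end{lemma}

\begin{proof}
We use rational equivariant cohomology for the circle $\rho(S^1)$, which acts
with finite stabilizers. Since $\Xo$ and $F_i$ have the cohomology of spheres,
\[
H^*_\rho(\Xo)=\Q[c]/(c^m),\qquad H^*_\rho(F_i)=\Q[c]/(c^{e_i}),
\qquad c\in H^2_\rho.
\]
By induction on $i$, all terms of the Gysin sequences are concentrated in even
degrees. They therefore break into short exact sequences
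\[
0\to H_\rho^{*-2k_i}(F_i)\to H^*_\rho(W_i)\to H^*_\rho(W_{i-1})\to0 .
\]
It follows that $H^*_\rho(W_i)$ is a quotient of $H^*_\rho(\Xo)$ of dimension
$e_0+\dots+e_i$. Comparing the lowest degree of the kernel in the sequence
above gives $k_i=e_0+\dots+e_{i-1}$. Finally, $k_i-l_i=k_i+k_{i+1}-m$.
\end{proof}

The next lemma is the place where integer coefficients are essential.

\begin{lemma}
\label{lem:attach}
Let $i<r$ and $q=2k_{i+1}-1$. Let $D$ be a small ball of complex dimension
$k_{i+1}$ that meets $S_{i+1}$ transversally at its centre $x$. Then
\[
H^q(W_i,W_{i-1})\to H^q(W_i)\to H^q(D\setminus\{x\})
\]
are isomorphisms of infinite cyclic groups.
\end{lemma}

\begin{proof}
By the Thom isomorphism, $H^*(W_j,W_{j-1})\cong H^{*-2k_j}(F_j)$. This is $\Z$
in degrees $2k_j$ and $2k_{j+1}-1$ and zero in all other degrees. Hence
\[
H^s(W_{i-1})=0\ \text{ for } s\geqslant2k_i,\qquad
H^s(\Xo,W_{i+1})=0\ \text{ for } s<2k_{i+2}.
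\]
Since $q-1\geqslant 2k_i$, the first map in the statement is an isomorphism.
Since $0<q<2m-2$, both $H^q(\Xo)$ and $H^{q+1}(\Xo)$ vanish. Together with
$q+2<2k_{i+2}$, this gives isomorphisms
\[
H^q(W_i)\cong H^{q+1}(\Xo,W_i)\cong H^{q+1}(W_{i+1},W_i).
\]
The last group is generated by the Thom class of $S_{i+1}$, which restricts to
a generator of $H^{q+1}(D,D\setminus\{x\})\cong H^q(D\setminus\{x\})$.
\end{proof}

We now turn this into a statement about the local structure of $X^i$.

\begin{definition}
\emph{Property $(P_i)$} holds if there are homogeneous functions
$u=(u_1,\dots,u_{k_i})$ in $R$, of slopes less than $a_i$, whose common zero
set is $X^i$ and whose differentials are linearly independent along $S_i$.
\end{definition}

Property $(P_0)$ holds trivially. Under $(P_i)$, the scheme $\{u=0\}\cap\Xo$
has codimension $k_i$, so it is a local complete intersection. It is smooth
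outside $X^{i+1}$, which has codimension $e_i\geqslant1$ in it. Hence it is
reduced and equal to $X^i\cap\Xo$, and $S_i$ is dense in it.

\begin{lemma}
\label{lem:degree}
Assume $(P_i)$ with $i<r$, and let $x\in S_{i+1}$. Let $\pr$ be a holomorphic
retraction of a neighbourhood of $x$ in $X$ onto a neighbourhood $B$ of $x$ in
$S_{i+1}$.
\begin{enumerate}
\item Let $h=(h_1,\dots,h_{e_i})$ be $\lambda_i$-invariant elements of $R$,
each of some positive degree, that define a finite map $\Fb_i\to\C^{e_i}$ of
degree $\delta$. Then $(u,h,\pr)\colon X\to\C^{k_{i+1}}\times B$ is finite of
local degree $\delta$ at $x$.
\item The map of germs $(\pi_i,\pr)\colon(X^i,x)\to(\Fb_i\times B,(o,x))$ is
finite and bimeromorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $X^i$ we have $h=h\circ\pi_i$, so the zero set of $(u,h)$ is $X^{i+1}$.
We obtain a map of pairs
\[
(u,h)\colon(W_i,W_{i-1})\to\bigl(\C^{k_{i+1}}\setminus\{0\},\{u\neq0\}\bigr).
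\]
It is transverse to the submanifold $\{u=0\}=\C^{e_i}\setminus\{0\}$, whose
preimage is $S_i$. The map $h\circ\pi_i\colon S_i\to\C^{e_i}\setminus\{0\}$
induces multiplication by $\delta$ on $H^{2e_i-1}$. By naturality of the Thom
isomorphism, $(u,h)$ induces multiplication by $\delta$ on the relative
cohomology in degree $q=2k_{i+1}-1$. For the target pair, this relative group
maps isomorphically to $H^q(\C^{k_{i+1}}\setminus\{0\})$. Now take
$D\subset\pr^{-1}(x)$ in Lemma~\ref{lem:attach}. It shows that $(u,h)|_D$ has
local degree $\delta$ at $x$, which proves the claim.

(2) Functions $h$ as in (1) exist by graded Noether normalization. Near $x$
the scheme $\{u=0\}$ is reduced and equal to $X^i$. By (1), the finite flat
map $(h,\pr)\colon(X^i,x)\to\C^{e_i}\times B$ has degree $\delta$. It factors
as $(h\times\id)\circ(\pi_i,\pr)$, and $h\times\id$ also has degree $\delta$.
The germ of $\Fb_i\times B$ is irreducible, because the link of $\Fb_i$ is a
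connected manifold. So $(\pi_i,\pr)$ is finite of degree one.
\end{proof}

\section{Equations for the strata}
\label{sect4}

In this section we show that $(P_i)$ implies $(P_{i+1})$ as long as $k_i<l_i$.
Let $C_i$ be the normalization of $\Fb_i$. It is a positively graded affine
$T$-variety, consisting of $F_i$ and a vertex, which we again call $o$.

\subsection{Cohomology with support in a stratum}

Since $S_j$ is smooth of codimension $k_j$ in $W_j$, the local cohomology
sheaves $\cH^s_{S_j}(\Omega^p)$ vanish for $s\neq k_j$. The fundamental class
of $S_j$ is an invariant section of $\cH^{k_j}_{S_j}(\Omega^{k_j})$. In terms
of local equations $u_1,\dots,u_{k_j}$ it is
\[
[S_j]=\left[\frac{du_1\wedge\dots\wedge du_{k_j}}{u_1\cdots u_{k_j}}\right].
\]
Multiplication by this class gives an equivariant map
\[
\gamma_j\colon H^q(F_j,\cO)\to H^{q+k_j}_{S_j}(W_j,\Omega^{k_j}),\qquad
\gamma_j(\alpha)=\pi_j^*\alpha\cdot[S_j].
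\]

\begin{lemma}
\label{lem:weights}
All weights of $\lambda_j$ on $H^*_{S_j}(W_j,\Omega^p)$ are nonnegative. For
$p=k_j$, the map $\gamma_j$ is an isomorphism onto the part of weight zero.
\end{lemma}

\begin{proof}
Let $N$ be the normal bundle of $S_j$. The sheaf $\cH^{k_j}_{S_j}(\Omega^p)$
has an exhaustive increasing filtration by the order of the pole, with
quotients
\[
\cG_d=\Sym^dN\otimes\det N\otimes\Omega^p_X|_{S_j},\qquad d\geqslant0 .
\]
Along $F_j$, the weights of $N$ are the absolute values of the negative
cotangent weights. So all weights of $\cG_d|_{F_j}$ are nonnegative. For
$p=k_j$, weight zero occurs only when $d=0$, and only on the trivial line
bundle $\det N\otimes\det N^\vee$ generated by $[S_j]$.

The morphism $\pi_j\colon S_j\to F_j$ is affine. The algebra
$\pi_{j*}\cO_{S_j}$ has nonnegative weights, and its part of weight zero is
$\cO_{F_j}$. By the graded Nakayama lemma, $\pi_{j*}\cG_d$ has nonnegative
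weights and has the same part of weight zero as $\cG_d|_{F_j}$. Taking a weight
space is exact, and cohomology commutes with direct limits. Both claims follow.
\end{proof}

\begin{lemma}
\label{lem:nonzero}
Let $\alpha\in H^q(F_i,\cO)$ be a nonzero class of negative degree. Then the
image of $\gamma_i(\alpha)$ in $H^{q+k_i}(W_i,\Omega^{k_i})$ is nonzero.
\end{lemma}

\begin{proof}
The class $\alpha$ is $\lambda_i$-invariant, so it is an eigenvector for the
torus generated by $\rho$ and $\lambda$. Let $\chi$ be its weight. For $j<i$,
the $\lambda_j$-weight of $\chi$ is a positive multiple of
$(a_i-a_j)\deg\alpha$, and hence negative. By Lemma~\ref{lem:weights}, $\chi$
does not occur in $H^*_{S_j}(W_j,\Omega^{k_i})$. Consider the exact sequences
\[
\dots\to H^s_{S_j}(W_j,\Omega^{k_i})\to H^s(W_j,\Omega^{k_i})
\to H^s(W_{j-1},\Omega^{k_i})\to\cdots .
\]
Those with $j<i$ show inductively that $\chi$ does not occur in
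$H^*(W_{i-1},\Omega^{k_i})$. The one with $j=i$ then shows that forgetting the
support is injective in weight $\chi$. Finally, $\gamma_i(\alpha)\neq0$ by
Lemma~\ref{lem:weights}.
\end{proof}

\subsection{Smoothness along the next stratum}

A singularity of $X^i$ along $S_{i+1}$ allows one of these classes to be
extended across $S_{i+1}$.

\begin{lemma}
\label{lem:local}
Assume $(P_i)$ with $i<r$. Put $k=k_i$, $e=e_i$ and
\[
Y=S_i\cup S_{i+1},\qquad \cE=\Omega^k_X|_Y,\qquad
du=du_1\wedge\dots\wedge du_k\in H^0(Y,\cE).
\]
Then at least one of the following holds.
\begin{enumerate}
\item $C_i$ is smooth, and $Y$ is smooth at some point of $S_{i+1}$.
\item There is a nonzero $\alpha\in H^{e-1}(F_i,\cO)$ of negative degree such
that $\pi_i^*\alpha\cdot du\in H^{e-1}(S_i,\cE)$ is the restriction of a class
in $H^{e-1}(Y,\cE)$.
\end{enumerate}
\end{lemma}

The proof is local and is given in Appendix~\ref{appx}.

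\begin{prop}
\label{prop:smooth}
Assume $(P_i)$ and $k_i<l_i$. Then $C_i$ is smooth, and $X^i$ is smooth at a
general point of $S_{i+1}$.
\end{prop}

\begin{proof}
Note that $i<r$, since $l_r=0$. Suppose that the conclusion fails. Then
alternative (2) of Lemma~\ref{lem:local} holds, and we use the notation of that
lemma.

The subscheme $Y\subset W_{i+1}$ is cut out by the regular sequence $u$, so
$\cH^s_Y(\Omega^k)=0$ for $s\neq k$. The sheaf map
$\eta\mapsto[\eta/(u_1\cdots u_k)]$ from $\cE$ to $\cH^k_Y(\Omega^k)$ therefore
induces
\[
H^{e-1}(Y,\cE)\to H^{k+e-1}_Y(W_{i+1},\Omega^k)\to H^{k+e-1}(W_{i+1},\Omega^k).
\]
Let $\beta$ be the image of an extension of $\pi_i^*\alpha\cdot du$. The
restriction of $\beta$ to $W_i$ is the image of $\gamma_i(\alpha)$. It has
negative degree, and it is nonzero by Lemma~\ref{lem:nonzero}.

The complement of $W_{i+1}$ in the smooth variety $\Xo$ is empty or has
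codimension $k_{i+2}\geqslant k+e+1$. So the cohomology of $\Omega^k$ in degree
$k+e$ with support in this complement vanishes, and $\beta$ extends to $\Xo$.
Restriction preserves degrees, and we conclude that
\[
H^{k+e-1}(\Xo,\Omega^k)_j\neq0\qquad\text{for } j=\deg\alpha<0 .
\]
But $k+(k+e-1)<k+e+l_i-1=m-1$, which contradicts \eqref{eq:van1}.
\end{proof}

\subsection{The induction}

\begin{lemma}
\label{lem:step}
Assume $(P_i)$ and $k_i<l_i$. Assume also that $i=0$ or that $X$ is
Cohen--Macaulay. Then $\Fb_i\cong\C^{e_i}$, and $(P_{i+1})$ holds.
\end{lemma}

\begin{proof}
We first show that $X^i$ is normal. For $i=0$ this is part of the definition of
a cone. Otherwise $u$ is a regular sequence in $R$, and the scheme $\{u=0\}$ is
Cohen--Macaulay. Its singular locus lies in $X^{i+1}$ and, by
Proposition~\ref{prop:smooth}, misses a dense open subset of $S_{i+1}$. The
singular locus thus has codimension at least two, and Serre's criterion
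applies.

It follows that $\pi_i$ lifts to a morphism $X^i\to C_i$. The variety $C_i$ is
smooth and positively graded, so it is an affine space with homogeneous
coordinates. Pull these back to $X^i$ and lift them to homogeneous elements
$w=(w_1,\dots,w_{e_i})$ of $R$. They have slope $a_i$, and their restriction to
$\Fb_i$ is inverse to the normalization map. In particular
$\Fb_i\cong\C^{e_i}$.

The zero set of $(u,w)$ is $X^{i+1}$. Apply Lemma~\ref{lem:degree}(1) with
$h=w$ and $\delta=1$. It shows that $(u,w,\pr)$ is a local isomorphism at every
point of $S_{i+1}$. Hence the differentials of $(u,w)$ are independent along
$S_{i+1}$.
\end{proof}

\begin{lemma}
\label{lem:CM}
The cone $X$ is Cohen--Macaulay.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:step} with $i=0$, we have
$F_0\cong\C^{e_0}\setminus\{0\}$, and $(P_1)$ holds. The open stratum $S_0$ is
a bundle of affine spaces over $F_0$, so $\Cl(S_0)=0$. Its complement $X^1$ has
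codimension $e_0$. If $e_0=1$, then the only divisor in $X^1$ is the closure of
$S_1$, which is the divisor of $u_1$. In all cases $\Cl(X)=0$.

So there is a nowhere vanishing $m$-form $\Theta$ on $\Xo$. It is unique up to
a constant, and therefore homogeneous. Evaluating at a point of $F_0$, where
$k_0=0<l_0$, we see that its $\lambda_0$-weight is positive. Evaluating at a
point of $F_r$, we see that its $\lambda_r$-weight is negative. This means that
\[
a_0\deg\Theta<\wt_\lambda(\Theta)<a_r\deg\Theta,
\]
and so $\deg\Theta>0$. Let $0<q<m-1$. The group
\[
H^q(\Xo,\cO)_j\cong H^q(\Xo,\Omega^m)_{j+\deg\Theta}
\]
vanishes for $j<0$ by \eqref{eq:van1}, and for $j\geqslant0$ by
\eqref{eq:van2}. Since $R$ is normal, it has depth $m$ at the vertex.
\end{proof}

Replacing $\lambda$ by its inverse reverses the order of the slopes, exchanges
the families $X^i$ and $X_i$, and exchanges $k_i$ and $l_i$. We can therefore
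run the induction from both ends.

\begin{prop}
\label{prop:middle}
Let $i$ be the least index with $k_i\geqslant l_i$. Then $k_i\geqslant1$, and
there are homogeneous functions $u_1,\dots,u_{k_i}$ of slopes less than $a_i$
and $v_1,\dots,v_{l_i}$ of slopes greater than $a_i$ that form a regular
sequence in $R$ and satisfy
\[
R/(u)=\cO(X^i),\qquad R/(u,v)=\cO(\Fb_i).
\]
If $k_i>l_i$, then $\Fb_i$ is smooth.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:index} the index $i$ exists and is positive, so
$k_i\geqslant1$. Lemmas~\ref{lem:step} and~\ref{lem:CM} give $(P_i)$, and hence
the functions $u$. For all $j>i$ we have $l_j<k_j$. So the same lemmas, applied
to the inverse of $\lambda$, give functions $v$ with zero set $X_i$ whose
differentials are independent along $F_i$. If $l_i<k_i$, one more application
of Lemma~\ref{lem:step} from this end shows that $\Fb_i$ is smooth.

The zero set of $(u,v)$ is $\Fb_i$, which has codimension $k_i+l_i$. Since $R$
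is Cohen--Macaulay, $(u,v)$ is a regular sequence, and both quotient rings are
Cohen--Macaulay. Along $F_i$ the forms $du_\mu$ have negative
$\lambda_i$-weights and the forms $dv_\mu$ have positive ones, so together they
are independent. Hence both quotient rings are generically reduced, and
therefore reduced.
\end{proof}

\section{Proofs of the main results}
\label{sect5}

\subsection{The equation of the cone}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $i$, $u$ and $v$ as in Proposition~\ref{prop:middle}. If $\Fb_i$ is
smooth, then $R$ is regular at the vertex, because its quotient by a regular
sequence is. In that case $R$ is a polynomial ring in homogeneous generators,
which is case (1). So assume that $\Fb_i$ is singular. Then $k_i=l_i$. We write
$k=k_i$ and $e=e_i$, so that $m=2k+e$.

\smallskip
\emph{Step 1: $X$ is a complete intersection.}
Lift a minimal set of homogeneous generators of $\cO(\Fb_i)$ to homogeneous
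elements $z=(z_0,\dots,z_{e+c-1})$ of $R$. They have slope $a_i$, and
$c\geqslant1$. By the graded Nakayama lemma, $(u,z,v)$ generate $R$. Since
$z=z\circ\pi_i$ on $X^i$, the map
\[
(\pi_i,v)\colon X^i\to\Fb_i\times\C^k
\]
is a closed embedding. Both sides have dimension $e+k$ and the target is
integral, so it is an isomorphism.

The variety $X^i$ is a local complete intersection away from the vertex of $X$,
and in particular at the points $(o,v)$ with $v\neq0$. Such points exist
because $k\geqslant1$. So $\Fb_i$ is a complete intersection at $o$, and its
ideal in $\C[z]$ is generated by homogeneous polynomials
$f_1,\dots,f_c\in(z)^2$. These polynomials vanish on $X^i$. Hence there are
homogeneous polynomials
\[
g_j=f_j(z)+\sum_{\mu=1}^k u_\mu G_{j\mu}(u,z,v),\qquad j=1,\dots,c,
\]
in the ideal $I\subset\C[u,z,v]$ of $X$, with each $G_{j\mu}$ homogeneous. As
$u$ is a regular sequence in $R$, the module $I/(u)I$ is the ideal of $X^i$ in
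$\C[z,v]$, which is generated by the $f_j$. Therefore the $g_j$ generate $I$.

A nonzero $G_{j\mu}$ has positive $\lambda_i$-weight, and the only variables of
positive $\lambda_i$-weight are the $v_\mu$. Thus
\begin{equation}
\label{eq:Gv}
G_{j\mu}\in(v_1,\dots,v_k).
\end{equation}

\smallskip
\emph{Step 2: $X$ is a hypersurface.}
For $v\neq0$ the point $(0,0,v)$ lies in the smooth variety $\Xo$, and at this
point
\[
dg_j=\sum_\mu G_{j\mu}(0,0,v)\,du_\mu .
\]
So the $c\times k$ matrix $(G_{j\mu}(0,0,v))$ has rank $c$ for all $v\neq0$. It
vanishes at $v=0$ by \eqref{eq:Gv}. In particular $c\leqslant k$, and the zero
locus of the maximal minors is nonempty of codimension $k$ in $\C^k$. A
nonempty zero locus of the maximal minors of a $c\times k$ matrix has
codimension at most $k-c+1$ \cite{EN62}. Hence $c=1$, and we write the equation
of $X$ as
\[
g=f(z)+\sum_\mu u_\mu G_\mu .
\]

\smallskip
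\emph{Step 3: the quadratic part.}
By \eqref{eq:Gv}, the points $(u,0,0)$ lie in $X$, and the derivatives
$\partial_ug$ and $\partial_zg$ vanish there. Since $\Xo$ is smooth, each of
the weighted homogeneous maps $\C^k\to\C^k$ given by
\[
v\mapsto\partial_ug(0,0,v),\qquad u\mapsto\partial_vg(u,0,0)
\]
vanishes only at the origin. These maps are therefore finite, and their
Jacobian determinants are not identically zero. The two determinants are
$\Delta(0,0,v)$ and $\Delta(u,0,0)$, where
\[
\Delta=\det\left(\frac{\partial^2g}{\partial u_\mu\,\partial v_\nu}\right).
\]
The polynomial $\Delta$ is homogeneous. Its $\lambda_i$-weight is nonnegative
because $\Delta(0,0,v)\neq0$, and nonpositive because $\Delta(u,0,0)\neq0$. So
the weight is zero, and $\Delta(0,0,v)$ is a nonzero constant.

This means that the matrix $(\partial G_\mu/\partial v_\nu)$ is invertible at
the origin. Hence $(u,z,G_1,\dots,G_k)$ is a system of homogeneous coordinates
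on $\C^{m+1}$, and in these coordinates $g$ has the form \eqref{eq:normal}. The
hypersurface $f=0$ is $\Fb_i$, so its singularity is isolated and its link is
an integral homology sphere. The functions $(u,z,v)$ form a minimal set of
generators of $R$, and the weights of such a set are independent of its choice.
The $z_j$ all have slope $a_i$, so their weights are proportional by the choice
of $\lambda$ in Section~\ref{slopes}.

\smallskip
\emph{The converse.}
Let $f$ be as in the statement. Scale its weights so that its degree is even,
and give $u_\mu$ and $v_\mu$ half of that degree. This grading and the $k$
actions $(u_\mu,v_\mu)\mapsto(tu_\mu,t^{-1}v_\mu)$ generate a torus of
dimension $k+1$, for which \eqref{eq:normal} is a cone. The link of an isolated
hypersurface singularity is an integral homology sphere if and only if the
characteristic polynomial of the monodromy takes the value $\pm1$ at $1$
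\cite[Section 8]{Mil68}. Adding a term $uv$ in new variables does not change
the monodromy \cite{ST71}. So the link of \eqref{eq:normal} is an integral
homology sphere. It is simply connected because $m\geqslant3$
\cite[Theorem 5.2]{Mil68}.
\end{proof}

\subsection{Sasakian structures on exotic spheres}

\begin{proof}[Proof of Theorem~\ref{thm:sasaki}]
Write $n=2m-1$. Clearly (1) implies (2). Assume (2). The automorphism group is
compact and the Reeb field is central in its Lie algebra, so the Reeb flow lies
in a torus of dimension at least two. By Theorem~\ref{thm:main}, $M$ is either
the standard sphere or a homotopy sphere that is the link of a hypersurface
singularity. In the second case it bounds the Milnor fibre, which is
parallelizable \cite{Mil68}. This proves (3).

Assume (3). By \cite{Bri66}, $M$ is the link of a hypersurface
\eqref{eq:normal} with
\begin{equation}
\label{eq:bri}
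\begin{aligned}
k&=\tfrac{m-2}{2},& f&=z_0^2+z_1^3+z_2^{6j-1},\ \ j\geqslant1,
&&\text{if $m$ is even},\\
k&=\tfrac{m-1}{2},& f&=z_0^2+z_1^{d},\ \ d\geqslant3\text{ odd},
&&\text{if $m$ is odd}.
\end{aligned}
\end{equation}
This is a cone for a torus of dimension $k+1\geqslant2$. A Reeb field with
irrational direction gives an irregular Sasakian structure on $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Apply Theorem~\ref{thm:main} to the complexification $T$ of a maximal torus of
automorphisms. In case (2), the weights of the $z_j$ and of the products
$u_\mu v_\mu$ all lie on one line. So the weights of the coordinates span a
space of dimension at most $k+1$. Since the action is effective,
\[
\dim T\leqslant k+1\leqslant\left\lfloor\frac{m-1}{2}\right\rfloor+1
=\left\lfloor\frac n4\right\rfloor+1 .
\]
A larger rank therefore forces $X\cong\C^m$, whose link is the standard sphere.
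The examples \eqref{eq:bri} have $k=\lfloor n/4\rfloor$, so they attain the
bound.
\end{proof}

\appendix

\section{Local computations}
\label{appx}

Here we prove Lemma~\ref{lem:local}. We use the following standard facts about
a reduced complete intersection $V$ in a smooth variety. The dualizing sheaf
$\omega_V$ is locally generated by a residue form $\sigma$. The Jacobian ideal
$J_V$ is generated by the maximal minors of the Jacobian matrix of the
equations. It is a Fitting ideal of $\Omega^1_V$, and so it does not depend on
the embedding. The restrictions of ambient forms of degree $\dim V$ generate
exactly $J_V\sigma$. Finally, if the normalization $\nu\colon V'\to V$ is
smooth, then the trace map gives an inclusion
$\nu_*\omega_{V'}\subset\omega_V$.

\subsection{Graded complete intersections}

\begin{lemma}
\label{lem:jac}
Let $C=\Spec A$ be a positively graded normal complete intersection of
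dimension $e\geqslant2$ whose singular locus is the vertex $o$. Then $H^e_o(A)$
contains a nonzero element of negative degree that is annihilated by $J_C$.
\end{lemma}

\begin{proof}
Let $\omega=A\sigma$ be the canonical module, with its natural grading as a
module of forms. By graded local duality \cite[Section 3.6]{BH98}, the elements
of $H^e_o(A)_{-j}$ annihilated by $J_C$ form the dual space of
$(\omega/J_C\omega)_j$. We must therefore find a form of positive degree
outside $J_C\omega$.

If $\deg\sigma>0$, then $\sigma$ is such a form, because $C$ is singular.
Otherwise let $y\in A$ be a nonzero element of the least positive degree $d$.
For a suitable $N$, the nonzero form $y^N\sigma$ satisfies
\[
0<\deg(y^N\sigma)\leqslant d .
\]
The module $J_C\omega$ is generated by forms $dy_1\wedge\dots\wedge dy_e$ with
$y_1,\dots,y_e\in A$ of positive degree. These forms have degree at least
$ed>d$. Hence $y^N\sigma\notin J_C\omega$.
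\end{proof}

\subsection{Extension across a stratum}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Recall that $Y$ is a reduced complete intersection in $W_{i+1}$, that it is
smooth along $S_i$, and that $S_{i+1}$ has codimension $e$ in $Y$. The
coefficients of $du$ in a local frame of $\cE$ generate $J_Y$.

\smallskip
\emph{The case $e\geqslant2$.}
By Serre's criterion $Y$ is normal. So $\pi_i$ lifts to a morphism
$\pi\colon Y\to C_i$, and $\pi^{-1}(o)=S_{i+1}$. Let $x\in S_{i+1}$. By
Lemma~\ref{lem:degree}(2), the map
\[
(\pi,\pr)\colon(Y,x)\to(C_i\times B,(o,x))
\]
is finite and bimeromorphic. Its target is normal, so it is an isomorphism. If
$C_i$ is smooth, then alternative (1) holds.

Otherwise $C_i$ is a singular complete intersection, and the local product
structure shows that $J_Y=J_{C_i}\cO_Y$ near $S_{i+1}$. Take
\[
\alpha\in H^e_o(\cO_{C_i})\cong H^{e-1}(F_i,\cO)
\]
as in Lemma~\ref{lem:jac}. Since $Y$ is Cohen--Macaulay, the sheaves
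$\cH^s_{S_{i+1}}(\cE)$ vanish for $s<e$. So the obstruction to extending
$\pi^*\alpha\cdot du$ to $Y$ lies in
\[
H^e_{S_{i+1}}(Y,\cE)=H^0\bigl(Y,\cH^e_{S_{i+1}}(\cO_Y)\otimes\cE\bigr).
\]
In a local frame of $\cE$, its components are the products of the coefficients
of $du$ with the pull-back of $\alpha$ to $\cH^e_{S_{i+1}}(\cO_Y)$. That
pull-back is annihilated by $J_{C_i}\cO_Y=J_Y$. The obstruction vanishes, and
alternative (2) holds.

\smallskip
\emph{The case $e=1$.}
Now $C_i$ is an affine line, with a homogeneous coordinate $t$ of positive
degree. Suppose that alternative (1) fails, so that $Y$ is singular at every
point of $S_{i+1}$. We show that $\alpha=t^{-1}$ has the required property,
that is, that $t^{-1}du$ is a regular section of $\cE$.

Near a point $x\in S_{i+1}$ choose holomorphic coordinates $(y,b)$ on $X$ with
$b=\pr$ and $S_{i+1}=\{y=0\}$. By Lemma~\ref{lem:degree}(2), the normalization
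of the germ $(Y,x)$ is a map
\[
\nu\colon(\C\times B,(0,x))\to(Y,x),\qquad \nu(t,b)=(y(t,b),b).
\]
Here $y(0,b)=0$, and $(0,b)$ is the only preimage of the point $b\in S_{i+1}$.
If $\partial_ty(0,b)$ were nonzero, then $\nu$ would be an immersion at $(0,b)$
and $Y$ would be smooth at $b$. Hence $y(t,b)$ is divisible by $t^2$.

It follows that every ambient form of degree $\dim Y$ pulls back under $\nu$ to
a form divisible by $t$. Thus, for each $g\in J_Y$, the form $t^{-1}g\sigma$ is
holomorphic on the normalization. It is therefore a section of
$\omega_Y=\cO_Y\sigma$, and $t^{-1}g$ is holomorphic on $Y$. When $g$ is
algebraic, $t^{-1}g$ is also rational, and so it is regular. Applying this to
the coefficients of $du$ in an algebraic frame proves alternative (2).
\end{proof}

\begin{thebibliography}{BGK05}

\bibitem[AN54]{AN54}
Y.~Akizuki and S.~Nakano, Note on Kodaira--Spencer's proof of Lefschetz
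theorems, \emph{Proc. Japan Acad.} 30 (1954).

\bibitem[Bai56]{Bai56}
W.~L. Baily, The decomposition theorem for $V$-manifolds,
\emph{Amer. J. Math.} 78 (1956).

\bibitem[Bai57]{Bai57}
W.~L. Baily, On the imbedding of $V$-manifolds in projective space,
\emph{Amer. J. Math.} 79 (1957).

\bibitem[BB73]{BB73}
A.~Bia{\l}ynicki-Birula, Some theorems on actions of algebraic groups,
\emph{Ann. of Math.} 98 (1973).

\bibitem[BG08]{BG08}
C.~P. Boyer and K.~Galicki, \emph{Sasakian Geometry}, Oxford University Press,
2008.

\bibitem[BGK05]{BGK05}
C.~P. Boyer, K.~Galicki and J.~Koll\'ar, Einstein metrics on spheres,
\emph{Ann. of Math.} 162 (2005).

\bibitem[Bre72]{Bre72}
G.~E. Bredon, \emph{Introduction to Compact Transformation Groups}, Academic
Press, 1972.

\bibitem[Bri66]{Bri66}
E.~Brieskorn, Beispiele zur Differentialtopologie von Singularit\"aten,
\emph{Invent. Math.} 2 (1966).

\bibitem[BH98]{BH98}
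W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay Rings}, revised edition,
Cambridge University Press, 1998.

\bibitem[CS18]{CS18}
T.~C. Collins and G.~Sz\'ekelyhidi, K-semistability for irregular Sasakian
manifolds, \emph{J. Differential Geom.} 109 (2018).

\bibitem[CS19]{CS19}
T.~C. Collins and G.~Sz\'ekelyhidi, Sasaki--Einstein metrics and K-stability,
\emph{Geom. Topol.} 23 (2019).

\bibitem[EN62]{EN62}
J.~A. Eagon and D.~G. Northcott, Ideals defined by matrices and a certain
complex associated with them, \emph{Proc. Roy. Soc. London Ser. A} 269 (1962).

\bibitem[Fuj90]{Fuj90}
T.~Fujita, \emph{Classification Theories of Polarized Varieties}, Cambridge
University Press, 1990.

\bibitem[Kem78]{Kem78}
G.~Kempf, The Grothendieck--Cousin complex of an induced representation,
\emph{Adv. Math.} 29 (1978).

\bibitem[KO73]{KO73}
S.~Kobayashi and T.~Ochiai, Characterizations of complex projective spaces and
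hyperquadrics, \emph{J. Math. Kyoto Univ.} 13 (1973).

\bibitem[LS13]{LS13}
A.~Liendo and H.~S\"u\ss, Normal singularities with torus actions,
\emph{Tohoku Math. J.} 65 (2013).

\bibitem[LST22]{LST22}
Y.~Liu, T.~Sano and L.~Tasin, Infinitely many families of Sasaki--Einstein
metrics on spheres, arXiv:2203.08468.

\bibitem[Mil68]{Mil68}
J.~Milnor, \emph{Singular Points of Complex Hypersurfaces}, Princeton
University Press, 1968.

\bibitem[Mum61]{Mum61}
D.~Mumford, The topology of normal singularities of an algebraic surface and a
criterion for simplicity, \emph{Publ. Math. IH\'ES} 9 (1961).

\bibitem[Neu83]{Neu83}
W.~D. Neumann, Abelian covers of quasihomogeneous surface singularities,
\emph{Proc. Sympos. Pure Math.} 40, Part 2 (1983).

\bibitem[Sai71]{Sai71}
K.~Saito, Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen,
\emph{Invent. Math.} 14 (1971).

\bibitem[Sea19]{Sea19}
J.~Seade, On Milnor's fibration theorem and its offspring after 50 years,
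\emph{Bull. Amer. Math. Soc.} 56 (2019); numbering as in arXiv:1810.08673.

\bibitem[ST71]{ST71}
M.~Sebastiani and R.~Thom, Un r\'esultat sur la monodromie,
\emph{Invent. Math.} 13 (1971).

\bibitem[S\"us18]{Sus18}
H.~S\"u\ss, On irregular Sasaki--Einstein metrics in dimension $5$,
arXiv:1806.00285.

\bibitem[Tel00]{Tel00}
C.~Teleman, The quantization conjecture revisited, \emph{Ann. of Math.} 152
(2000).

\bibitem[vC11]{vC11}
C.~van Coevering, Examples of asymptotically conical Ricci-flat K\"ahler
manifolds, \emph{Math. Z.} 267 (2011).

\end{thebibliography}

\end{document}
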